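\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\J}{\mathcal J}
\newcommand{\D}{\mathcal D}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Echoes in static spacetimes]{Echoes determine a static spacetime:\\
Inverse backscattering in even space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} {\it We ask whether observers who record only the echoes of their own signals can find the geometry of a static spacetime. The waves satisfy $(1+m(x))\partial_t^2u=\Delta u$ in $\R^{1+n}$, where $n$ is even and $m$ is bounded and compactly supported. For observers at infinity this is the inverse backscattering problem.

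When $n\geq4$, we prove that the backscattering data determine every non-zero $m$ of one sign among all real bounded coefficients. When $n=2$, we prove uniqueness for non-negative contrasts, and for non-negative Schr\"odinger potentials, that satisfy a Friedrichs inequality. The latter class contains all coefficients that are comparable to the characteristic function of an unknown Lipschitz domain. For observers at a finite distance, whose positions do not lie on an algebraic hypersurface, the echoes determine every non-negative $m$ in all even dimensions. No smallness, symmetry or condition on the light rays is assumed.}

\tableofcontents

\section{Introduction and main results}

This paper concerns formally determined inverse problems for waves on a static spacetime. Informally, the question is the following. An observer sends a signal and listens to what comes back to the same world line. If no observer hears the signal of any other, do the echoes determine the spacetime?

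The question grows out of the work of Kurylev, Lassas and Uhlmann \cite{KLU}. They showed that experiments near one world line determine the conformal structure of a causal diamond, and they asked how far the amount of measurements can be reduced. Their data pair all sources in an open set with observations in an open set. Here we discard every measurement in which the source and the receiver differ.

\subsubsection*{Notations}
Throughout the paper $n\geq2$ is even, and $S\subset\R^n$ is the unit sphere. We write $L^\infty_c$ for the real-valued, bounded, compactly supported functions on $\R^n$, and $\HH_l$ for the harmonic polynomials of degree at most $l$. A spherical harmonic is identified with the homogeneous harmonic polynomial that extends it. Inner products are linear in the first argument.

If $m\in L^\infty_c$ and $1+m$ has a positive lower bound, the wave equation of the static metric
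\[
g=-(1+m)^{-\frac{n-2}{n-1}}\,dt^2+(1+m)^{\frac1{n-1}}\,|dx|^2
\]
is $(1+m)\partial_t^2u=\Delta u$. We call $m$ the contrast. The condition $m\geq0$ says that the medium can delay signals but cannot advance them. For $n=2$ this is the usual model of a dielectric cylinder.

\subsection{Formulation of the inverse problem}

\subsubsection{Earlier studies}
With independent sources and receivers, a time-independent metric can be found by the boundary control method \cite{BK}. Many sources can be packed into one \cite{HLO}, but the wave is then still observed at many points. In the backscattering problem the data depend on $n$ variables, as does the unknown, and these methods do not apply.

For potentials, Eskin and Ralston \cite{ER1,ER2} proved local invertibility of the backscattering map near generic points; see also \cite{MU}. Stefanov proved generic uniqueness \cite{St2}, and uniqueness for ordered pairs $q_1\geq q_2$ \cite{St1}. Rakesh and Uhlmann \cite{RU1,RU2} treated pairs whose difference has controlled angular derivatives, both for plane waves and for point sources. For the acoustic equation, Stefanov and Uhlmann \cite{SU} proved uniqueness for speeds close to a constant, and Wang \cite{W} extended this to even dimensions. These two papers are the closest earlier work. Singularities of the coefficient can also be recovered \cite{GU,OPS}. For the related fixed angle problem, see \cite{RS,ORS}.

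Our results are global and do not restrict the difference of the two coefficients. The main point is that multiple scattering is used as a source of information instead of being estimated as an error. This parallels the use of non-linearity in \cite{KLU}.

\subsubsection{Definition of measurements}
We treat two equations together:
\begin{equation}\label{eq}
(\Delta+k^2+c(k)v)u=0\quad\hbox{in }\R^n,\qquad k>0,\quad v\in L^\infty_c .
\end{equation}
In the {\it acoustic case}, $v=m$ and $c(k)=k^2$. In the {\it Schr\"odinger case}, considered only for $n=2$, we take $v=q\geq0$ and $c(k)=-1$.

For $\omega\in S$, let $u$ be the solution of \eqref{eq} for which $u-e^{ik\omega\cdot x}$ is outgoing, and put
\[
b_v(k,\omega)=c(k)\int e^{ik\omega\cdot x}v(x)u(x)\,dx .
\]
Up to a known non-zero factor, this is the scattering amplitude in the direction $-\omega$. We say that $v_1$ and $v_2$ have {\it the same backscattering data} if $b_{v_1}=b_{v_2}$ on a non-empty open subset of $(0,\infty)\times S$. Since $b_v$ is real-analytic, the equality then holds everywhere.

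Let $G_k$ be the outgoing fundamental solution of $-\Delta-k^2$, and let $\mathcal G_m(k;x,y)$ be the outgoing Green function of $-\Delta-k^2(1+m)$. The {\it echo} at a point $x\notin\operatorname{supp}m$ is
\[
e_m(k,x)=\big(\mathcal G_m(k;x,y)-G_k(x-y)\big)\big|_{y=x}.
\]
It is the Fourier transform of the reflected wave that is produced and recorded on the world line $\R\times\{x\}$. It is real-analytic in $k>0$.

\subsection{Main results}

Our first result uses the following condition.

\medskip\noindent{\bf Condition A:} For every $l\geq0$, the bilinear form $(h,h')\mapsto\int m\,hh'\,dx$ is non-degenerate on $\HH_l$.
\medskip

Every non-zero $m$ with $m\geq0$ or $m\leq0$ satisfies Condition A. Also, if $m,\chi\in L^\infty_c$ and $0\leq\chi\not\equiv0$, then $m+t\chi$ satisfies it for all but countably many $t\in\R$. Indeed, each Gram determinant is a non-zero polynomial in $t$.

\begin{theorem}\label{thm1}
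Let $n\geq4$ be even and let $m_1,m_2\in L^\infty_c$. Assume that $m_1$ satisfies Condition A; for instance, assume that $0\leq m_1\not\equiv0$. If $m_1$ and $m_2$ have the same backscattering data, then $m_1=m_2$.
\end{theorem}

No sign condition is imposed on $m_2$. In the plane, which we identify with $\C$, we use an inequality that goes back to Friedrichs \cite{F}.

\medskip\noindent{\bf Condition B:} We have $0\leq v\not\equiv0$, and there is $C$ such that all holomorphic polynomials $f,g$ satisfy
\[
\inf_{\alpha\in\C}\|f-\alpha\|_{L^2(v\,dx)}\leq C\|f+\overline g\|_{L^2(v\,dx)} .
\]

\begin{theorem}\label{thm2}
Let $n=2$, and let $v_1,v_2\in L^\infty_c$ satisfy Condition B. If they have the same backscattering data, either in the acoustic case or in the Schr\"odinger case, then $v_1=v_2$.
\end{theorem}

By Lemma \ref{lemB} below, Condition B holds when $v$ is bounded above and below by positive constants on a bounded connected Lipschitz domain and vanishes outside it. It also holds for coefficients that tend to zero at the boundary at an arbitrary monotone rate, and this includes $C^\infty$ examples. The domain is not assumed to be known, and it may be different for $v_1$ and $v_2$.

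For observers at a finite distance, the sign alone suffices.

\begin{theorem}\label{thm3}
Let $n\geq2$ be even, and let $m_1,m_2\in L^\infty_c$ be non-negative and non-zero. Let $Z\subset\R^n$ be disjoint from their supports, and assume that no non-zero polynomial vanishes on $Z$. If $e_{m_1}(k,x)=e_{m_2}(k,x)$ for all $x\in Z$ and all $k$ in a non-empty open interval, then $m_1=m_2$.
\end{theorem}

For example, $Z$ may be a small ball, which corresponds to observers near one world line. It may also be a short arc of a suitable transcendental curve.

These theorems fall short of the full backscattering problem. They do not cover three space dimensions or contrasts that violate the stated conditions, and they cover potentials only in the plane. Unlike \cite{KLU}, they concern static metrics of a special form. Remark 6.1 explains where the method stops.

\medskip\noindent{\bf The outline of the proofs:}
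In even dimensions the free resolvent contains $\log k$. Its coefficient is the operator that radiates a wave and sends it back. In Section 2 we continue the data around $k=0$ and find that they determine the diagonal of the kernel of every spectral projection of a certain compact self-adjoint operator. In Section 3 we show that for small $k$ the eigenvalues of this operator form clusters, one for each degree of spherical harmonics. Passing from one cluster to the next performs the Gram--Schmidt process for harmonic polynomials with the weight $v$.

When $n\geq4$, the moments of $m$ can then be found degree by degree (Section 4). In the plane, the coefficients of the orthogonal polynomials are found up to periodic sequences, and a bound on the zeros of orthogonal polynomials shows that these sequences vanish (Section 5). At a finite distance the data give the Christoffel functions of $m$, and a trace inequality finishes the proof (Section 6).

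Several ingredients are known. The relation between the sheets of the resolvent is standard in the theory of resonances; see \cite{CH}. Low frequency expansions and harmonic moments have been used in inverse source problems \cite{LU,KM}. The density of products of harmonic functions is due to Calder\'on \cite{C}. Christoffel functions are used to reconstruct shapes from moments in \cite{GPSS}.

\section{Analysis of the echoes at low frequencies}

\subsection{The logarithmic term}
Let $B$ be an open ball of radius $R$, centered at $0$, that contains the supports of the coefficients. Define $\J_k:L^2(S)\to L^2(B)$ by
\[
\J_kf(x)=\int_Se^{ik\theta\cdot x}f(\theta)\,d\theta .
\]
We also write $G_k$ for convolution with $G_k$ on $L^2(B)$. Recall that
$G_k(x)=\frac i4\big(\frac{k}{2\pi|x|}\big)^{\nu}H^{(1)}_\nu(k|x|)$, where $\nu=\frac n2-1$ is an integer. The series of the Hankel function gives, for any fixed $k_*>0$,
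\begin{equation}\label{log}
G_k=G^0_k+\sigma(k)\J_k\J_k^*,\qquad
\sigma(k)=\frac{k^{n-2}}{(2\pi)^n}\Big(\frac{i\pi}2-\log\frac k{k_*}\Big).
\end{equation}
Here $G^0_k$ is a convolution operator on $L^2(B)$ that is an entire function of $k^2$. For real $k$ its kernel is real and even. When $n=2$, the kernel of $G_0^0$ is $\frac1{2\pi}\log(\rho/|x|)$, where $\rho$ is a constant multiple of $1/k_*$. In that case we choose $k_*$ so that $\rho>2R$. Then $G^0_0\geq0$ on $L^2(B)$.

Put
\[
V(k)=v\big(1-c(k)G^0_kv\big)^{-1}.
\]
For some $k_0\in(0,1)$ this is a holomorphic function of $k^2$ in $|k|<k_0$, and it is real and self-adjoint for real $k$. In the acoustic case $V(0)=m$. In the Schr\"odinger case
\begin{equation}\label{Vq}
V(0)=q^{1/2}\big(1+q^{1/2}G^0_0q^{1/2}\big)^{-1}q^{1/2},
\end{equation}
and the inverse exists because $G^0_0\geq0$.

Let $Q_l$ be the orthogonal projection in $L^2(S)$ onto the spherical harmonics of degree $l$. Let $\Lambda=\sum_llQ_l$ and $U=i^\Lambda$. Thus $U^2f(\theta)=f(-\theta)$. By the Funk--Hecke formula,
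\[
\J_k=E_k\,k^\Lambda U,\qquad E_kY(x)=\kappa_l\,j_l(k|x|)Y(x)\quad\hbox{if }Y=Q_lY .
\]
Here $j_l(t)=\Gamma(l+\nu+1)(2/t)^{l+\nu}J_{l+\nu}(t)$ is even and entire, $j_l(0)=1$, $|j_l(t)|\leq e^{|t|}$, and
\[
\kappa_l=\frac{2\pi^{n/2}}{2^l\,\Gamma(l+n/2)} .
\]
The factorial decay of $\kappa_l$ shows that $E_k$ is an entire function of $k^2$, both as a Hilbert--Schmidt operator into $L^2(B)$ and as a bounded operator into $C(\overline B)$. We define
\begin{equation}\label{T}
H(k)=E_{\bar k}^*V(k)E_k,\qquad T(k)=k^\Lambda H(k)k^\Lambda,\qquad M=H(0).
\end{equation}
The operators $H(k)$ and $T(k)$ are trace class, holomorphic in $|k|<k_0$, and self-adjoint for real $k$. Moreover, $H(k)=M+O(k^2)$. For spherical harmonics $Y,Y'$ of degrees $l,l'$,
\begin{equation}\label{M}
\langle MY,Y'\rangle=\kappa_l\kappa_{l'}\langle V(0)Y,Y'\rangle_{L^2(B)} .
\end{equation}

For a trace class operator $C$ on $L^2(S)$, let $\D(C)$ be the measure on $S$ given by
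\[
\int\varphi\,d\D(C)=\tr(\varphi\,UCU),\qquad\varphi\in C(S).
\]
Its mass is at most the trace norm of $C$. If $UCU$ has a smooth kernel, then $\D(C)$ is the restriction of that kernel to the diagonal. Finally, put
\[
\zeta(k)=c(k)\sigma(k)=\alpha(k)\Big(\frac{i\pi}2-\log\frac k{k_*}\Big),\qquad
\alpha(k)=\frac{c(k)k^{n-2}}{(2\pi)^n}.
\]
For $k>0$, the number $\alpha(k)$ is real and non-zero, so $\zeta(k)$ is not real.

\begin{lemma}\label{lem:b}
For $0<k<k_0$ we have $b_v(k,\cdot)=c(k)\,\D\big(T(1-\zeta(k)T)^{-1}\big)$, where $T=T(k)$.
\end{lemma}

\noindent{\bf Proof.}
Let $A=\J_k^*V\J_k=U^*TU$, and denote its kernel by $A(\theta,\omega)$. Put $a=\J_k^*(cvu)$, so that $b_v(k,\omega)=a(-\omega)$. The Lippmann--Schwinger equation $u=e^{ik\omega\cdot x}+G_k(cvu)$ and \eqref{log} give
\[
vu=V\big(e^{ik\omega\cdot x}+\sigma\J_ka\big),\qquad\hbox{and so}\qquad a=cA(\cdot,\omega)+\zeta Aa .
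\]
Hence $b_v(k,\omega)$ is the value at $(\omega,\omega)$ of the smooth kernel of
$cU^2A(1-\zeta A)^{-1}=cUT(1-\zeta T)^{-1}U$. \hfill$\square$

\subsection{Separation of the logarithm from the frequency}

\begin{lemma}\label{lem:cont}
Let $\Phi=\Phi_1/\Phi_2$, where $\Phi_1,\Phi_2$ are holomorphic in $\{|k|<k_0\}\times\C$. Assume that for each $k\in(0,k_0)$ the function $\Phi_2(k,\cdot)$ has only real zeros, and that $\tau^{-2}\Phi(k,\tau)$ is bounded in $\im\tau>1$. If $\Phi(k,\zeta(k))=0$ for all $k\in(0,k_0)$, then $\Phi(k,\cdot)\equiv0$ for these $k$.
\end{lemma}

\noindent{\bf Proof.}
The function
\[
s\mapsto\Phi_1\Big(e^s,\ \alpha(e^s)\big(\tfrac{i\pi}2-s+\log k_*\big)\Big)
\]
is holomorphic in $\operatorname{Re}s<\log k_0$ and vanishes for real $s$. Thus it vanishes identically. Taking $s=\log k-2\pi ij$, we see that $\Phi_1(k,\cdot)$ vanishes at the points $\zeta(k)+2\pi ij\alpha(k)$, $j\in\Z$. Those of them that lie in the half-plane $\im\tau>1$ violate the Blaschke condition. A bounded holomorphic function with these zeros is identically zero. \hfill$\square$

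\begin{proposition}\label{prop:F}
Assume that $v_1$ and $v_2$ have the same backscattering data, and let $T_1,T_2$ be the corresponding operators \eqref{T}. If $0<k<k_0$ and $F:\R\to\R$ satisfies $|F(\lambda)|\leq C|\lambda|$, then
\[
\D\big(F(T_1(k))\big)=\D\big(F(T_2(k))\big).
\]
\end{proposition}

\noindent{\bf Proof.}
Fix $\varphi\in C(S)$ and let
\[
\Phi(k,\tau)=\int\varphi\,d\D\big(T_1(1-\tau T_1)^{-1}-T_2(1-\tau T_2)^{-1}\big).
\]
The product of $\Phi$ and $\Phi_2=\det(1-\tau T_1)\det(1-\tau T_2)$ is holomorphic. For real $k$,
\[
\Phi(k,\tau)=\sum_{\lambda\neq0}\frac{\lambda c_\lambda}{1-\tau\lambda},\qquad
c_\lambda=\int\varphi\,d\D(P_{1,\lambda}-P_{2,\lambda}),
\]
where $P_{j,\lambda}$ is the projection onto $\ker(T_j-\lambda)$, and $\sum|\lambda c_\lambda|<\infty$. Since $|1-\tau\lambda|\geq|\im\tau|/|\tau|$ for real $\lambda$, Lemmas \ref{lem:b} and \ref{lem:cont} give $\Phi(k,\cdot)\equiv0$. The residues at $\tau=1/\lambda$ show that every $c_\lambda$ vanishes. Summing $F(\lambda)c_\lambda$ proves the claim. \hfill$\square$

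\section{Geometry of the eigenspaces}

Fix $l\geq-1$. Let $Q_-=\sum_{a\leq l}Q_a$ and $Q_+=1-Q_-$. For an operator $C$ we write $C_{+-}=Q_+CQ_-$, and similarly for the other blocks. We also write $C^{a,b}=Q_aCQ_b$. Assume that $M_{--}$ is invertible on the range of $Q_-$, and put
\[
\Gamma_0=M_{+-}M_{--}^{-1},\qquad N=M_{++}-M_{+-}M_{--}^{-1}M_{-+}.
\]
These operators are extended by zero to $L^2(S)$. For $l=-1$ the assumption is empty, $\Gamma_0=0$ and $N=M$. Let $\Pi=\Pi_l(k)$ be the spectral projection of $T(k)$ for the set $\{|\lambda|>k^{2l+1}\}$.

\begin{lemma}\label{lem:split}
As $k\to0+$ we have, with errors in the trace norm,
\begin{align}
T(1-\Pi)={}&k^{2l+2}N^{l+1,l+1}+k^{2l+3}\big(N^{l+2,l+1}+N^{l+1,l+2}\big)\label{small}\\
&-k^{2l+3}\big(N^{l+1,l+1}\Gamma_0^{l+1,l}+(\Gamma_0^{l+1,l})^*N^{l+1,l+1}\big)+O(k^{2l+4}).\nonumber
\end{align}
If $l\geq0$, then also
\begin{equation}\label{big}
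\Pi=Q_-+k^{|\Lambda-l|}\big(\Gamma_0+\Gamma_0^*+\Gamma_0Q_l\Gamma_0^*+O(k^2)\big)k^{|\Lambda-l|}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
For $l=-1$ we have $\Pi=0$ when $k$ is small, and \eqref{small} is immediate from \eqref{T}. Let $l\geq0$, and let $\Lambda_\pm$ be the restrictions of $\Lambda$ to the ranges of $Q_\pm$. For an operator $\Gamma$ from the range of $Q_-$ to that of $Q_+$, put $\widetilde\Gamma=k^{2\Lambda_+}\Gamma k^{-2\Lambda_-}$. Then $\|\widetilde\Gamma\|\leq k^2\|\Gamma\|$. For small $k$, the contraction principle in the ball $\|\Gamma-\Gamma_0\|\leq1$ therefore gives a solution of
\[
\Gamma=(H_{+-}+H_{++}\widetilde\Gamma)K^{-1},\qquad K=H_{--}+H_{-+}\widetilde\Gamma ,
\]
and this solution satisfies $\Gamma=\Gamma_0+O(k^2)$. Let
\[
X=k^{\Lambda_+}\Gamma k^{-\Lambda_-}=k^{|\Lambda-l|}\Gamma k^{|\Lambda-l|}=k\Gamma_0^{l+1,l}+O(k^2).
\]
The equation for $\Gamma$ says that
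\[
T\binom1X=\binom1X\,k^{\Lambda_-}Kk^{\Lambda_-}.
\]
Thus the graph of $X$ is invariant under $T$. As $K^{-1}$ is bounded, the eigenvalues of $T$ on this graph have modulus at least $C^{-1}k^{2l}$.

The orthogonal complement of the graph is also invariant. Hence
\[
T\binom{-X^*}1=\binom{-X^*}1\Sigma,\qquad
\Sigma=T_{++}-T_{+-}X^*=k^{\Lambda_+}\big(H_{++}-H_{+-}\Gamma^*\big)k^{\Lambda_+}.
\]
So $\Sigma=k^{\Lambda_+}(N+O(k^2))k^{\Lambda_+}$, and the eigenvalues of $T$ on the complement are $O(k^{2l+2})$. It follows that for small $k$ the operator $\Pi$ is the orthogonal projection onto the graph of $X$. Therefore
\[
T(1-\Pi)=\binom{-X^*}1\Sigma\,(1+XX^*)^{-1}\begin{pmatrix}-X&1\end{pmatrix}
=\Sigma-\Sigma X-X^*\Sigma+O(k^{2l+4}),
\]
which gives \eqref{small}. Also,
\[
\Pi=\binom1X(1+X^*X)^{-1}\begin{pmatrix}1&X^*\end{pmatrix}.
\]
Since $k^{|\Lambda-l|}Q_+=O(k)$, we have
\[
(1+X^*X)^{-1}=1-X^*(1+XX^*)^{-1}X=1+k^{|\Lambda-l|}O(k^2)k^{|\Lambda-l|}.
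\]
Together with $k^{2|\Lambda-l|}Q_-=Q_l+O(k^2)$, this gives \eqref{big}. The errors that arise from $\Gamma$ have bounded rank, so their operator norms and trace norms are comparable. \hfill$\square$

\medskip
Suppose that $v_1,v_2$ have the same backscattering data. Both $\Pi_l$ and $T(1-\Pi_l)$ are functions of $T$ of the kind allowed in Proposition \ref{prop:F}. Hence, for small $k>0$,
\begin{equation}\label{data}
\D(\Pi_l)\ \hbox{ and }\ \D\big(T(1-\Pi_l)\big)\ \hbox{ are the same for $v_1$ and $v_2$.}
\end{equation}
Below, $\delta$ denotes the difference between a quantity for $v_1$ and the same quantity for $v_2$.

\section{Determination of the contrast in dimensions $n\geq4$}

Let $Z_a(x,\omega)$ be the kernel of $Q_a$, extended as a homogeneous harmonic polynomial in $x$. It is a positive multiple of $|x|^aC^\nu_a(\omega\cdot x/|x|)$, where $C_a^\nu$ is the Gegenbauer polynomial.

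\begin{lemma}\label{lem:Z}
Let $n\geq4$, $f\in L^\infty_c$, $b\in\{a,a+1\}$ and $d=a+b$. If
\[
\int f(x)Z_a(x,\omega)Z_b(x,\omega)\,dx=0\quad\hbox{for all }\omega\in S,
\]
then $\int fP\,dx=0$ for every homogeneous polynomial $P$ of degree $d$.
\end{lemma}

\noindent{\bf Proof.}
For $\nu>0$ and $a\leq b$, Dougall's formula \cite[Thm.\ 6.8.2]{AAR} states that $C_a^\nu C_b^\nu$ is a linear combination of $C^\nu_{d-2j}$, $0\leq j\leq a$, with strictly positive coefficients. Thus
\[
\sum_{j=0}^ac_j\int f(x)|x|^{2j}Z_{d-2j}(x,\omega)\,dx=0,\qquad c_j>0 .
\]
The $j$-th term is a spherical harmonic of degree $d-2j$ in $\omega$, so each term vanishes. Hence $f$ is orthogonal to $|x|^{2j}Y(x)$ for every $Y$ of degree $d-2j$ and every $j\leq a=\lfloor d/2\rfloor$. These polynomials span the homogeneous polynomials of degree $d$. \hfill$\square$

\medskip\noindent{\bf Proof of Theorem \ref{thm1}.}
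Suppose that $m_1\neq m_2$. By the Weierstrass theorem there is a smallest $d\geq0$ such that $m_1-m_2$ has a non-zero moment of degree $d$. By \eqref{M}, the block $M^{a,b}$ depends only on moments of degree $a+b$. Therefore
\begin{equation}\label{low}
\delta M^{a,b}=0\qquad\hbox{when }a+b<d .
\end{equation}
Choose $l\geq-1$ so that $d=2l+2$ or $d=2l+3$. By \eqref{low} the two coefficients have the same block $M_{--}$, and it is invertible by Condition A. So Lemma \ref{lem:split} applies to both.

The block $\Gamma_0^{l+1,l}$ and the difference $N^{l+1,l+1}-M^{l+1,l+1}$ involve only moments of degree at most $2l+1$. The difference $N^{l+2,l+1}-M^{l+2,l+1}$ involves only moments of degree at most $2l+2$. Hence \eqref{small} and \eqref{low} give
\[
\delta\big(T(1-\Pi)\big)=k^dC+O(k^{d+1}),
\]
where
\[
C=\begin{cases}\delta M^{l+1,l+1},&d=2l+2,\\
\delta M^{l+2,l+1}+\delta M^{l+1,l+2},&d=2l+3.\end{cases}
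\]
By \eqref{data}, $\D(C)=0$. On the other hand, \eqref{M} yields
\[
\D(\delta M^{a,b})(\omega)=i^{a+b}\kappa_a\kappa_b\int(m_1-m_2)(x)Z_a(x,\omega)Z_b(x,\omega)\,dx ,
\]
which is symmetric in $a$ and $b$. By Lemma \ref{lem:Z}, all moments of $m_1-m_2$ of degree $d$ vanish. This contradicts the choice of $d$. \hfill$\square$

\section{Determination of the coefficient in the plane}

In this section $n=2$. Lemma \ref{lem:Z} is then false, since the product of two Chebyshev polynomials is a combination of only two such polynomials. We use the projections $\Pi_l$ for all $l$ at once.

\subsection{Orthogonal harmonic polynomials}

\begin{lemma}\label{lemB}
Let $\Omega\subset\R^2$ be a bounded connected domain and let $v\in L^\infty_c$ vanish outside $\Omega$. Condition B holds in each of the following cases.

(i) $\Omega$ is Lipschitz and $C^{-1}\leq v\leq C$ in $\Omega$.

(ii) $\partial\Omega$ is smooth and $C^{-1}\phi(r)\leq v\leq C\phi(r)$ in $\Omega$. Here $r$ is the distance to $\partial\Omega$, and $\phi:(0,\infty)\to(0,\infty)$ is non-decreasing.
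\end{lemma}

\noindent{\bf Proof.}
On a bounded connected Lipschitz domain, the Ne\v cas inequality states that
$\inf_\alpha\|f-\alpha\|_{L^2}\leq C\|\nabla f\|_{H^{-1}}$; see \cite[Ch.\ I, \S2]{GR}. For holomorphic $f,g$ we have $\overline\partial f=0$ and $\partial f=\partial(f+\overline g)$. This proves (i).

In case (ii), let $s_0>0$ be small. The domains $\Omega_s=\{r>s\}$, $0\leq s\leq s_0$, are images of $\Omega$ under diffeomorphisms that are uniformly bounded in $C^2$ together with their inverses. So the Ne\v cas constants are uniform. If $\alpha$ is the mean of $f$ over $\Omega_{s_0}$, we get
\[
\|f-\alpha\|^2_{L^2(\Omega_s)}\leq C\|f+\overline g\|^2_{L^2(\Omega_s)},\qquad0\leq s\leq s_0 .
\]
Integrate this against the measure $\phi(0+)\delta_0+d\phi$ on $[0,s_0)$. The resulting weight is comparable to $v$ almost everywhere. \hfill$\square$

\medskip
Let $v$ satisfy Condition B, and write $\|\cdot\|_v$ for the norm of $L^2(v\,dx)$. Put $\mathfrak h(f,g)=\langle V(0)f,g\rangle$. In the acoustic case $\mathfrak h(f,f)=\|f\|_v^2$, and in the Schr\"odinger case \eqref{Vq} shows that these two quantities are comparable. In particular, $\mathfrak h$ is positive definite on polynomials.

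For $a\geq1$, let $\pi_a$ be the element of $z^a+\HH_{a-1}$ that is $\mathfrak h$-orthogonal to $\HH_{a-1}$. For $1\leq p<a$, let $s_p(a)$ be the coefficient of $z^{a-p}$ in $\pi_a$.

\begin{lemma}\label{lem:zeros}
For each fixed $p\geq1$,
\[
s_p(a)=\frac{s_1(a)^p}{p!}+O(a^{p-1})\qquad\hbox{as }a\to\infty .
\]
\end{lemma}

\noindent{\bf Proof.}
Let $P_a$ be the monic holomorphic orthogonal polynomials in $L^2(v\,dx)$. By Fej\'er's theorem their zeros lie in the convex hull of the support of $v$, and hence in $|z|\leq R$. Their minimizing property gives $\|P_a\|_v\leq\|zP_{a-1}\|_v\leq R\|P_{a-1}\|_v$.

Write $\pi_a=f+\overline g$ with holomorphic $f,g$ and $f=P_a+\sum_{j=1}^ac_jP_{a-j}$. The polynomial $\pi_a$ minimizes $\mathfrak h$ on $z^a+\HH_{a-1}$, and this set contains $P_a$. So $\|\pi_a\|_v\leq C\|P_a\|_v$. By Condition B, for $1\leq j<a$,
\[
|c_j|\,\|P_{a-j}\|_v\leq\inf_\alpha\|f-\alpha\|_v\leq C\|P_a\|_v\leq CR^j\|P_{a-j}\|_v .
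\]
Thus $|c_j|\leq CR^j$, uniformly in $a$.

Let $t_p$ be the coefficient of $z^{a-p}$ in $P_a$. The coefficient of $z^{a-p}$ in $P_{a-j}$ is, up to sign, an elementary symmetric function of degree $p-j$ of at most $a$ bounded numbers. It is therefore $O(a^{p-j})$, and so $s_p(a)=t_p+O(a^{p-1})$. In particular $s_1(a)=t_1+O(1)$, and $t_1=O(a)$.

Finally, expand the $p$-th power of the sum of the zeros of $P_a$. There are $O(a^{p-1})$ terms in which an index is repeated. Hence $t_p=t_1^p/p!+O(a^{p-1})$, and the claim follows. \hfill$\square$

\subsection{Step-by-step determination of the Gram matrix}
We use the orthonormal basis $e_a=(2\pi)^{-1/2}e^{ia\theta}$, $a\in\Z$, and write $C_{ab}=\langle Ce_b,e_a\rangle$. The degree of $e_a$ is $|a|$, and $\kappa_l=2\pi/(2^l\,l!)$. The Fourier coefficients of $\D(C)$ are
\begin{equation}\label{four}
\D_j(C):=\int e^{-ij\theta}\,d\D(C)=\sum_{a-b=j}i^{|a|+|b|}C_{ab}.
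\end{equation}

The matrix of $M$ has a unique block Cholesky factorization $M=LDL^*$. Here $D_{ab}=0$ unless $|a|=|b|$, and $L_{ab}$ is the entry of the identity matrix unless $|a|>|b|$. Each entry of this product, and of $L^{-1}$, is a finite sum. As $V(0)$ is real, $M_{-a,-b}=\overline{M_{ab}}$. The same symmetry holds for $L$, $D$ and $\Gamma_0$.

We call the entries $L_{ab}$ with $|a|-|b|=p$ the {\it $p$-th band} of $L$. The objects of Section 3 are
\begin{equation}\label{chol}
\Gamma_0=L_{+-}L_{--}^{-1},\qquad N^{l+1,l+1}=D^{l+1,l+1}.
\end{equation}
If $|a|-|b|=p\geq1$, it follows that
\begin{equation}\label{band}
(L^{-1})_{ab}=-L_{ab}+\dots,\qquad(\Gamma_0)_{ab}=L_{ab}+\dots\quad\hbox{when }|b|\leq l<|a|,
\end{equation}
where the dots stand for polynomials in the entries of the bands below $p$.

The vector $(L^*)^{-1}e_a$ is orthogonal, with respect to $M$, to all $e_b$ with $|b|<|a|$. For $a\geq1$, \eqref{M} therefore shows that $E_0(L^*)^{-1}e_a$ is a multiple of $\pi_a$. Comparing coefficients gives
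\begin{equation}\label{sp}
s_p(a)=\frac{\kappa_{a-p}}{\kappa_a}\,\overline{(L^{-1})_{a,a-p}}
=\frac{2^p\,a!}{(a-p)!}\,\overline{(L^{-1})_{a,a-p}} .
\end{equation}

\begin{proposition}\label{prop:M}
Under the assumptions of Theorem \ref{thm2}, $\delta M=0$.
\end{proposition}

\noindent{\bf Proof.}
{\bf Step 1: the matrix $D$.}
By \eqref{data}, \eqref{small} and \eqref{chol}, $\D(\delta D^{l,l})=0$ for every $l\geq0$. We have $D_{ll}=D_{-l,-l}$ and $D_{-l,l}=\overline{D_{l,-l}}$. Formula \eqref{four} with $j=0$ and $j=2l$ thus gives $\delta D=0$.

Next we prove by induction on $p\geq1$ that the $p$-th band of $\delta L$ vanishes. Assume that this holds for the bands below $p$. By the symmetry of $L$, it is enough to consider $\delta L_{b+p,\pm b}$ for $b\geq0$. In \eqref{big}, the entry $(a,b)$ carries the factor $k^{w(a,b)}$, where
\[
w(a,b)=\big||a|-l\big|+\big||b|-l\big| .
\]
When \eqref{big} is substituted in \eqref{four}, the infinite sums are controlled by the trace norm, because $\sum_{a-b=j}|C_{ab}|$ is at most the trace norm of $C$.

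\smallskip\noindent{\bf Step 2: the entries $L_{l+p,-l}$.}
Let $l\geq0$ and $a-b=2l+p$. Then $w(a,b)\geq|a|+|b|-2l\geq p$. Equality holds exactly for the pairs $(a,b)=(l+j,\,-l-p+j)$, $0\leq j\leq p$.

The pairs with $j=p$ and $j=0$ contribute equal terms, which come from $\Gamma_0$ and $\Gamma_0^*$. The other pairs contribute entries of $\Gamma_0Q_l\Gamma_0^*$, and these involve only the bands $j$ and $p-j$ of $L$. By the induction hypothesis and \eqref{band},
\[
\D_{2l+p}(\delta\Pi_l)=2\,i^{2l+p}k^p\,\delta L_{l+p,-l}+O(k^{p+1}).
\]
The left side vanishes by \eqref{data}. So $\delta L_{l+p,-l}=0$ for all $l\geq0$, including $\delta L_{p,0}=0$.

\smallskip\noindent{\bf Step 3: a recurrence for $\beta_b=\delta L_{b+p,b}$.}
Let $l\geq p$ and $a-b=p$. Suppose first that $a>0>b$. Then $|a|+|b|=p$, so both degrees are less than $l$. Only the error term of \eqref{big} contributes to this entry, which is $O(k^{2l-p+2})=O(k^{p+2})$.

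For all other pairs we have $\big||a|-|b|\big|=p$. Hence $w(a,b)\geq p$, with equality exactly when $l$ lies in the closed interval between $|a|$ and $|b|$. The terms of order $k^p$ come from the entries of $\Gamma_0$ with $l-p<b\leq l$, and from the equal entries of $\Gamma_0^*$ at $(-b,-b-p)$. Therefore
\[
\D_p(\delta\Pi_l)=2\,i^pk^p\sum_{b=l-p+1}^l(-1)^b\beta_b+O(k^{p+1}).
\]
By \eqref{data}, the sum vanishes for every $l\geq p$.

If $p=1$, this says that $\beta_b=0$ for $b\geq1$. If $p\geq2$, subtracting the sums for consecutive values of $l$ shows that the sequence $(-1)^b\beta_b$, $b\geq1$, has period $p$.

\smallskip\noindent{\bf Step 4: the periodic sequence vanishes.}
Let $p\geq2$. The first bands agree, so $\delta s_1(a)=0$ by \eqref{sp}. Lemma \ref{lem:zeros}, applied to both coefficients, gives $\delta s_p(a)=O(a^{p-1})$. By \eqref{sp} and \eqref{band},
\[
|\beta_{a-p}|=\frac{(a-p)!}{2^p\,a!}\,|\delta s_p(a)|=O(a^{-1}).
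\]
A periodic sequence that tends to zero is zero. This completes the induction. Hence $\delta L=0$, and with Step 1 we get $\delta M=0$. \hfill$\square$

\medskip\noindent{\bf Proof of Theorem \ref{thm2}.}
By Proposition \ref{prop:M} and \eqref{M},
\begin{equation}\label{forms}
\langle(V_1(0)-V_2(0))h,h'\rangle=0
\end{equation}
for all harmonic polynomials $h,h'$. In the acoustic case this says that $\int(m_1-m_2)z^a\overline z^{\,b}\,dx=0$ for all $a,b\geq0$. Thus $m_1=m_2$.

Consider the Schr\"odinger case. Let $B'\Subset B$ be a concentric disc that contains both supports. The operators $V_j(0)$ depend only on the values of a function in $B'$, and their outputs are supported in $B'$. By approximation, \eqref{forms} holds for all $h,h'$ that are harmonic near $\overline{B'}$.

Let $u_1\in H^1(B)$ solve $(-\Delta+q_1)u_1=0$. Then $h=u_1+G^0_0(q_1u_1)$ is harmonic in $B$, and $u_1=h-G_0^0V_1(0)h$. The function $u_2=h-G^0_0V_2(0)h$ solves $(-\Delta+q_2)u_2=0$. Taking $h'(y)=\log(\rho/|x-y|)$ in \eqref{forms}, we see that $u_1(x)=u_2(x)$ for $x\in B\setminus\overline{B'}$.

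The roles of $q_1$ and $q_2$ can be exchanged. So the equations $(-\Delta+q_j)u=0$ have the same Cauchy data on $\partial B$. In a smooth bounded planar domain, the set of Cauchy data determines a potential in $L^p$, $p>2$. This theorem is due to Bukhgeim \cite{B} and, with this regularity, to Bl\aa sten, Imanuvilov and Yamamoto \cite{BIY}. Hence $q_1=q_2$. \hfill$\square$

\section{Observations at a finite distance}

We return to the acoustic case in any even dimension, with $0\leq m\not\equiv0$. The reciprocal of the harmonic Christoffel function is
\[
\mathcal K_l(x)=\sup\Big\{|h(x)|^2\ ;\ h\in\HH_l,\ \int m|h|^2\,dy\leq1\Big\}.
\]
It is the sum of the squares of a real orthonormal basis of $\HH_l$ in $L^2(m\,dy)$. In particular, it is a polynomial in $x$.

\begin{proposition}\label{prop:K}
Let $m_1,m_2\in L^\infty_c$ be non-negative and non-zero, and let $x$ lie outside their supports. If $e_{m_1}(\cdot,x)=e_{m_2}(\cdot,x)$, then $\delta\mathcal K_l(x)=0$ for every $l\geq0$.
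\end{proposition}

\noindent{\bf Proof.}
Choose $B$ so that it contains $x$. Put $W=(1-k^2G^0_km)^{-1}$, $\mathcal U=W\J_k$ and $A=\J_k^*V\J_k$. The Green operator satisfies $\mathcal G_m=G_k+k^2G_km\,\mathcal G_m$. With $Y=\J_k^*(1+k^2m\,\mathcal G_m)$, formula \eqref{log} gives $\mathcal G_m=WG_k^0+\sigma\,\mathcal UY$. Substituting this in the definition of $Y$ gives $Y=\mathcal U^*+\zeta AY$. Hence
\[
\mathcal G_m=WG^0_k+\sigma\,\mathcal U(1-\zeta A)^{-1}\mathcal U^* .
\]

For real $k$, define $\eta(k)\in L^2(S)$ by $\langle g,\eta(k)\rangle=(WE_kg)(x)$, and let
\[
\phi(k,\tau)=\big\langle(1-\tau T)^{-1}k^\Lambda\eta,\ k^\Lambda\eta\big\rangle .
\]
The vector $\eta(k)$ is real and extends holomorphically to $|k|<k_0$. Thus $\det(1-\tau T)\,\phi(k,\tau)$ extends holomorphically as well. The formula for $\mathcal G_m$ shows that
\[
k^2\,\delta e_m(k,x)=k^2r(k)+\zeta(k)\,\delta\phi(k,\zeta(k)).
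\]
Here $r(k)$ is the value at $(x,x)$ of the kernel of $k^2G_k^0\,\delta V\,G_k^0$, and it is holomorphic in $k$. By Lemma \ref{lem:cont}, $k^2r(k)+\tau\,\delta\phi(k,\tau)$ vanishes for all $\tau$. Taking $\tau=0$ gives $r=0$, and therefore $\delta\phi=0$.

Since $m\geq0$, we have $V(k)\geq0$ and $T(k)\geq0$ for small $k>0$. Take $\tau=-k^{-2l-1}$. We conclude that the number
\[
\big\langle(T+k^{2l+1})^{-1}k^\Lambda\eta,k^\Lambda\eta\big\rangle
=\sup_{f\neq0}\frac{|\langle g,\eta(k)\rangle|^2}{\langle H(k)g,g\rangle+k^{2l+1}\|f\|^2},\qquad g=k^\Lambda f,
\]
is the same for $m_1$ and $m_2$. It remains to show that it tends to $\mathcal K_l(x)$ as $k\to0+$.

We have $\langle g,\eta(0)\rangle=(E_0g)(x)$ and $\langle Mg,g\rangle=\int m|E_0g|^2dy$. Also, $E_0$ maps the range of $Q_-$ onto $\HH_l$. If $g=Q_-g$ is fixed, then $k^{2l+1}\|f\|^2\leq k\|g\|^2$. So the lower limit is at least $\mathcal K_l(x)$.

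Conversely, normalize the denominator to be one. Then $\|Q_+g\|^2\leq k^{2l+2}\|f\|^2\leq k$ and $\langle H(k)g,g\rangle\leq1$. As $H(k)\geq0$ and $M_{--}$ is positive definite, $Q_-g$ stays bounded. Every limit point $g_0$ of $g$ therefore satisfies $g_0=Q_-g_0$ and $\langle Mg_0,g_0\rangle\leq1$. So the upper limit is at most $\mathcal K_l(x)$. \hfill$\square$

\medskip\noindent{\bf Proof of Theorem \ref{thm3}.}
By analyticity, the echoes at the points of $Z$ agree for all $k>0$. By Proposition \ref{prop:K}, the polynomial $\delta\mathcal K_l$ vanishes on $Z$. It therefore vanishes on $\R^n$.

Fix a real basis of $\HH_l$, let $J=\dim\HH_l$, and let $\mathsf M_j$ be the Gram matrix of this basis in $L^2(m_j\,dx)$. Write $\mathcal K_l^{(j)}$ for the polynomial that corresponds to $m_j$. Then
\[
\tr(\mathsf M_2^{-1}\mathsf M_1)=\int m_1\mathcal K_l^{(2)}\,dx=\int m_1\mathcal K_l^{(1)}\,dx=J .
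\]
In the same way, $\tr(\mathsf M_1^{-1}\mathsf M_2)=J$. The eigenvalues $\mu_1,\dots,\mu_J$ of $\mathsf M_2^{-1/2}\mathsf M_1\mathsf M_2^{-1/2}$ are positive and satisfy $\sum_i(\mu_i+\mu_i^{-1})=2J$. Thus they are all equal to one, and $\mathsf M_1=\mathsf M_2$.

As $l$ is arbitrary, $m_1-m_2$ is orthogonal to all products of two harmonic polynomials. For $n=2$ these products include all monomials $z^a\overline z^{\,b}$. For $n\geq4$ we apply Lemma \ref{lem:Z}. In both cases all moments of $m_1-m_2$ vanish, and so $m_1=m_2$. \hfill$\square$

\medskip\noindent{\bf Remark 6.1.}
The parity of $n$ enters through Lemma \ref{lem:cont}. In odd dimensions the analogue of $\sigma(k)$ is a polynomial, and continuation around $k=0$ gives no new values of the spectral parameter. If Condition A fails, eigenvalues that belong to harmonics of low degree can be as small as those of higher degree, and Lemma \ref{lem:split} no longer separates them. Condition B is used only in Lemma \ref{lem:zeros}, and we do not know whether it can be replaced by $0\leq v\not\equiv0$. The proofs rely on analytic continuation of exact data, and we claim no stability estimate.

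\end{document}
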